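\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmHMW}{Theorem HMW}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ca}{\mathcal C}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Limiting rotating vortex patches]{The branches of rotating vortex patches\\ end in right-angle corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\ge3$ we prove that the global branch of $m$-fold symmetric rotating vortex patches bifurcating from the disc is precompact, and that every limit point at its far end is a rotating patch with exactly $m$ corners of $90^\circ$. We also prove that the cat's-eye pattern of streamlines persists along the whole branch. These are the two conjectures of Hassainia, Masmoudi and Wheeler. In addition, we construct rotating patches with right-angle corners for every $m\ge2$; they were known to exist only for $m\ge12$. The proofs rest on a positivity property: along the branch, the Schwarz function of the boundary is a probability generating function.
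\end{abstract}

\maketitle

\section{Introduction}

A bounded Jordan domain $D\subset\C$ is a \emph{V-state} with angular velocity $\Omega$ if, for a suitable constant, the relative stream function
\[
\psi(z)=-\frac1{2\pi}\int_D\log|z-\zeta|\,dA(\zeta)+\frac\Omega2|z|^2-\text{const}
\]
vanishes on $\p D$. For a Lipschitz domain this says that the vorticity $\mathbf 1_{e^{i\Omega t}D}$ solves the two-dimensional Euler equations.

Fix an integer $m\ge2$. We call $D$ \emph{symmetric} if $D=\{re^{i\theta}:0\le r<R(\theta)\}$ with $R$ positive, continuous, even and $2\pi/m$-periodic. We call it \emph{normalized} if also $R(0)=1$. Dilations preserve V-states and their angular velocities. A normalized patch \emph{has $m$ right-angle corners} if $R$ is real analytic on $(0,2\pi/m)$, is $C^1$ on $[0,2\pi/m]$, and satisfies $R'(0+)=-1$.

\subsection*{Known results}
Branches of symmetric V-states bifurcating from the disc were found numerically by Deem and Zabusky \cite{DZ}. They were constructed locally by Burbea \cite{B} and by Hmidi, Mateu and Verdera \cite{HMV}. In 1984 Wu, Overman and Zabusky \cite{WOZ} followed them numerically and found that, for $m\ge3$, they end in patches with $90^\circ$ corners. Overman \cite{O} gave a formal local analysis of these corners. Hassainia, Masmoudi and Wheeler continued the branches globally.

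\begin{thmHMW}[{\cite[Theorem 1.1 and \S2.2]{HMW}}]
For $m\ge3$ there is a curve $(D_s,\Omega_s)$, $s\in[0,\infty)$, of symmetric V-states with real analytic boundaries and logarithmic capacity $1$, such that:
\begin{enumerate}
\item[(a)] $\Omega_s$ and $R_s\in C^1$ depend continuously on $s$;
\item[(b)] $D_0$ is the unit disc and $\Omega_0=(m-1)/(2m)$;
\item[(c)] $R_s'<0$ on $(0,\pi/m)$ for $s>0$;
\item[(d)] $\min_{\p D_s}|\p_r\psi_s|\to0$ as $s\to\infty$.
\end{enumerate}
\end{thmHMW}

In \cite{HMW} the exterior conformal maps $\phi_s(w)=w+O(1/w)$ depend continuously on $s$ in $C^{3+\alpha}$ and satisfy $\Re(w\phi_s'/\phi_s)>0$ on the circle. This gives (a).

Property (d) does not say how the branch degenerates. The boundary could develop a radial tangent, pinch at the origin, or collapse to a vortex sheet. The last of these does happen for $m=2$, along the Kirchhoff ellipses. Two conjectures were made in \cite{HMW}.
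\begin{itemize}
\item Conjecture 1.3: patches with $90^\circ$ corners exist as (weak) limits of $D_s$ as $s\to\infty$. This is the analogue of the Stokes conjecture for water waves \cite{AFT}.
\item Conjecture 1.4: the cat's-eye phase portrait, proved there for small $s$, holds for all $s>0$.
\end{itemize}

Wang, Zhang and Zhou \cite{WZZ} proved that if a V-state with $0<\Omega<1/2$ is Lipschitz, then its singular points are finitely many right-angle corners. Huang, Tong and Zheng \cite{HTZ} recently gave the first construction of V-states with such corners, for all $m\ge12$, by a fixed-point method. Their patches are not known to be connected to the branches, and they record Conjecture 1.3 as open.

\subsection*{New results}
From now on each $D_s$ is dilated so that $R_s(0)=1$.

\begin{theorem}[The end of the branch]\label{T1}
Let $m\ge3$. For every $s>0$,
\begin{equation}\label{Om}
\frac{m-2}{2m}<\Omega_s<\frac{m-1}{2m}.
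\end{equation}
Every sequence $s_n\to\infty$ has a subsequence along which $\Omega_{s_n}\to\Omega_*$ and $R_{s_n}\to R_*$, uniformly and in $C^\infty_{\rm loc}(0,2\pi/m)$. The limit $\{r<R_*(\theta)\}$ is a V-state with $m$ right-angle corners. Its angular velocity is $\Omega_*$, which also satisfies \eqref{Om}, and $R_*$ is strictly decreasing on $[0,\pi/m]$.
\end{theorem}

\begin{theorem}[Cat's eyes]\label{T2}
Let $m\ge3$ and $s>0$. Apart from the origin, $\psi_s$ has exactly $2m$ critical points: $m$ nondegenerate saddles and $m$ nondegenerate centres, all outside $\overline{D_s}$. Adjacent saddles are joined by two heteroclinic orbits, which enclose a region of periodic orbits around one centre. All other nonconstant orbits of $\dot z=\nabla^\perp\psi_s$ are polar graphs.

For the limiting patches of Theorem \ref{T1}, the stagnation points are exactly the origin, the $m$ corners, and $m$ nondegenerate centres.
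\end{theorem}

\begin{theorem}[All symmetries]\label{T3}
For every $m\ge2$ there is a V-state with $m$ right-angle corners whose angular velocity satisfies \eqref{Om}. For this patch, and for each limit in Theorem \ref{T1},
\begin{equation}\label{asym}
|\arg(1-z)|=\frac\pi4-\frac{\pi(3-8\Omega)+o(1)}{8\log(1/|1-z|)}\qquad\text{as }z\to1,\ z\in\p D .
\end{equation}
\end{theorem}

As in the theory of Stokes waves, the limit in Theorem \ref{T1} is taken along subsequences. We do not prove that the limiting patch is unique. Theorem HMW is the only result on V-states that we use, and the existence statement in Theorem \ref{T3} does not depend on it.

\subsection*{The method}
Put $\lambda=1-2\Omega$, and let
\[
\Ca_D(z)=\frac1\pi\int_D\frac{dA(\zeta)}{z-\zeta}
\]
be the Cauchy transform of $D$. It is continuous on $\C$, and
\[
\p_{\bar z}\Ca_D=\mathbf 1_D,\qquad 4\p_z\psi=(1-\lambda)\bar z-\Ca_D .
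\]
In a symmetric V-state we have $-\Delta\psi=\lambda$. So if $\lambda>0$, then
\begin{equation}\label{inside}
\psi=\frac\lambda4 f,\qquad f=c+2\Re H-|z|^2,\qquad \Ca_D=\bar z-\lambda H'\qquad\text{in }D,
\end{equation}
where $H$ is holomorphic in $D$ and $H(0)=0$. By symmetry, $H=\sum h_jz^j$ near $0$ with real $h_j$. Throughout, the index $j$ runs over $m,2m,3m,\dots$. If $D$ is normalized, then $c=1-2H(1)$.

An analytic boundary has a Schwarz function $S$, which is holomorphic near $\p D$ and equal to $\bar z$ on it \cite{Da}. The condition $f=0$ on $\p D$ and the last identity in \eqref{inside} become
\[
zS=c+H(z)+H(S),\qquad S=\lambda H'+\Ca_D .
\]
The second equation suggests that $\lambda H'$ is the regular part of the Laurent series of $S$. In this form the system contains no minus signs. If $h_j\ge0$, the first equation is a generating function identity for a branching process with mean offspring number $\mu=H'(1)$. We show that $h_j>0$ and $\mu<1$ along the whole branch. Compactness then follows from Scheff\'e's lemma, and corners appear exactly in the critical case $\mu=1$.

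The search for positive coefficients was prompted by the work of Plotnikov and Toland on Stokes waves \cite{PT}. Lemma \ref{cont} uses Lewy's idea \cite{L} of continuing across a free boundary by a complex ODE. Step 4 of Section \ref{S6} adapts a monotone quotient used in \cite{HTZ}.

\section{Positive solutions}

Let $\D$ be the open unit disc and $\T=\p\D$. Let $A$ be the Wiener algebra of series $\sum_{n\in\Z}a_nz^n$, with norm $\sum|a_n|$. We write $\succeq$ for coefficientwise inequality. The set
\[
K=\Big\{H=\sum h_jz^j:\ h_j\ge0,\quad \mu:=\sum jh_j\le1\Big\}
\]
is convex and compact in $A$. For $H\in K$ put $c=1-2H(1)\ge1-2/m$. Then $c>0$, except when $m=2$ and $H=z^2/2$. We study the equation
\begin{equation}\label{E}
zv=c+H(z)+H(v).
\end{equation}

\begin{lemma}\label{series}
Let $H\in K$. For $0<|z|\le1$, equation \eqref{E} has at most one root with $|v|\le|z|$. For $z\in\T$ there is such a root $S_H(z)$, and
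\[
zS_H(z)=\sum_{n\in m\Z}p_nz^n,\qquad p_n\ge0,\qquad\sum_n p_n=1 .
\]
The map $H\mapsto S_H$ is continuous from $K$ to $A$.
\end{lemma}

\begin{proof}
Since $|H'(v)|\le|v|$, we have $|H(v)-H(v')|<|z|\,|v-v'|$ for distinct $v,v'$ of modulus at most $|z|$. This gives uniqueness.

Iterate $v\mapsto(c+H(z)+H(v))/z$ in $A$, starting from $0$. The iterates have nonnegative coefficients and increase coefficientwise. Their norms are at most $1$, because $c+2H(1)=1$. So they converge in $A$ to a root $S_H$, whose exponents lie in $m\Z-1$. For $z=1$ the unique root is $v=1$, so $\sum p_n=1$.

If $H_k\to H$ in $K$, then $S_{H_k}\to S_H$ pointwise on $\T$, by uniqueness. By dominated convergence each Fourier coefficient converges. Probability vectors that converge coordinatewise to a probability vector converge in $\ell^1$ (Scheff\'e's lemma).
\end{proof}

Write $H(S_H)=\sum b_nz^n$. Then
\begin{equation}\label{pb}
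b_n\ge0,\qquad\sum_n b_n=H(1),\qquad p_0=c+b_0,\qquad p_j=h_j+b_j .
\end{equation}

\begin{definition}
A \emph{positive solution} is a pair $(H,\lambda)$ with $H\in K\setminus\{0\}$, $c>0$, $\lambda\ge1/m$, and
\begin{equation}\label{SC}
p_j=\lambda jh_j\qquad(j=m,2m,\dots).
\end{equation}
It is \emph{critical} if $\mu=1$.
\end{definition}

\begin{lemma}\label{bounds}
A positive solution satisfies $h_m>0$, $1/m<\lambda<2/m$, and
\begin{equation}\label{key}
\sum_j(\lambda j-2)h_j<0 .
\end{equation}
If $m\ge3$, then $h_j>0$ for all $j=m,2m,\dots$.
\end{lemma}

\begin{proof}
We have $S_H\succeq(c+H)/z$. In particular $b_{-j}\ge h_jc^j$, so $\sum_j b_j<H(1)$. Summing the identities $(\lambda j-1)h_j=b_j$ gives \eqref{key}. Since $\lambda j\ge2$ for $j\ge2m$, this forces $h_m>0$ and $\lambda m<2$.

Next, $H(S_H)\succeq h_mz^{-m}(c+H)^m$. Hence $b_m\ge c^{m-2}h_m^3>0$, which gives $\lambda m>1$. For $m\ge3$ we also get $b_{j+m}\ge c^{m-3}h_m^3h_j$, and the last assertion follows by induction.
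\end{proof}

\begin{proposition}\label{exist}
For every $m\ge2$ there is a critical positive solution.
\end{proposition}

\begin{proof}
For $\varepsilon>0$ and $H\in K$ define $G=\sum g_jz^j$ by
\[
\lambda_\varepsilon\, jg_j=p_j+\varepsilon(\delta_{j,m}+\delta_{j,2m}),\qquad\lambda_\varepsilon=2\varepsilon+\sum_jp_j .
\]
By Lemma \ref{series}, $H\mapsto G$ maps $K$ continuously into itself. Schauder's theorem gives a fixed point $H_\varepsilon$. It has $h_m>0$ and $h_{2m}>0$. Since $p_m\ge h_m$, we get $1/m<\lambda_\varepsilon\le1+2\varepsilon$.

Along a sequence $\varepsilon\to0$ we have $H_\varepsilon\to H$ in $K$ and $\lambda_\varepsilon\to\lambda\ge1/m$. By Lemma \ref{series}, the limit satisfies \eqref{SC} and $\lambda=\sum_jp_j$. Therefore $\mu=1$.

It remains to exclude $m=2$, $H=z^2/2$. In that case $S_H=z$, so $2h_2p_2=1$. But for $H_\varepsilon$ we have $p_4\ge h_4+2h_2p_2p_4$ and $0<p_4\le4\lambda_\varepsilon h_4$. Thus $1-2h_2p_2\ge1/(4\lambda_\varepsilon)$, and this inequality passes to the limit.
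\end{proof}

\section{From the series to the patch}

Let $(H,\lambda)$ be a positive solution, and put $f=c+2\Re H-|z|^2$ on $\overline\D$. Since $H\ne z^2/2$,
\begin{equation}\label{Hr}
|H'(v)|\le H'(r)<r\qquad\text{for }|v|\le r,\quad0<r<1 .
\end{equation}
Hence $r\p_rf=2\Re(zH')-2r^2<0$ for $0<r<1$. Moreover $f(0)=c>0$. On $\T$ we have $f\le0$, and since $h_m>0$, equality holds exactly when $z^m=1$. Therefore
\[
D_H:=\{z\in\overline\D:f(z)>0\}=\{r<R_H(\theta)\}
\]
is a normalized symmetric domain, and $\p D_H$ is the zero set of $f$. On $(0,2\pi/m)$ the function $R_H$ is real analytic and less than $1$.

\begin{proposition}\label{patch}
The domain $D=D_H$ is a V-state with $\Omega=(1-\lambda)/2$, and \eqref{inside} holds. Moreover,
\begin{equation}\label{outside}
z\,\Ca_D(z)=\sum_{n\le0}p_nz^n\qquad\text{for }|z|\ge1,
\end{equation}
and $S:=\Ca_D+\lambda H'$ satisfies $|S(z)|<|z|$ on $\overline\D\setminus\overline D$.
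\end{proposition}

\begin{proof}
Let $\Gamma=\D\setminus\overline D$, let $z\in\Gamma$, and put $r=|z|$. We first show that \eqref{E} has no root with $|v|=r$. Such a root has the form $v=\bar ze^{i\alpha}$ with $|\alpha|\le\pi$, and then
\[
r^2e^{i\alpha}-c=H(z)+H(\bar ze^{i\alpha}).
\]
The right side has modulus at most $2H(r)\le r^2$. Since $c>0$, this forces $|\alpha|<\pi/2$. In that range $2|\sin(j\alpha/2)|\le j|\sin\alpha|$ for all $j\ge2$. Taking imaginary parts gives
\[
r^2|\sin\alpha|\le|H(\bar ze^{i\alpha})-H(\bar z)|\le\sum_j2h_jr^j|\sin(j\alpha/2)|\le rH'(r)|\sin\alpha| .
\]
By \eqref{Hr}, $\alpha=0$. But then $f(z)=0$, which is false in $\Gamma$.

By Rouch\'e's theorem, the number of roots with $|v|<|z|$ is locally constant on $\Gamma$. Each component of $\Gamma$ borders on a point $z_0\in\p D\cap\D$, and at $z_0$ the number $\bar z_0$ is a simple root. As $z\to z_0$ in $\Gamma$, the nearby root satisfies
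\[
\frac v{\bar z}=1+\frac{f(z)}{|z_0|^2-\bar z_0H'(\bar z_0)+o(1)} .
\]
Here $f(z)<0$, and the denominator has positive real part by \eqref{Hr}. So $|v|<|z|$ for $z$ near $z_0$.

It follows that for every $z\in\Gamma$ there is exactly one root $S(z)$ with $|S(z)|<|z|$. It is simple, so $S$ is holomorphic in $\Gamma$. By the uniqueness in Lemma \ref{series}, $S$ extends continuously to $\overline\Gamma$, with $S=\bar z$ on $\p D$ and $S=S_H$ on $\T$. At points of $\T$ with $z^m\ne1$ we have $|S_H|<1$, because $p_0,p_m>0$.

Now define
\[
C(z)=\begin{cases}\bar z-\lambda H'(z),&z\in\overline D,\\ S(z)-\lambda H'(z),&z\in\overline\Gamma,\\ \sum_{n\le0}p_nz^{n-1},&|z|\ge1.\end{cases}
\]
By \eqref{SC}, $C$ is continuous on $\C$. The difference $C-\Ca_D$ is continuous, vanishes at infinity, and is holomorphic off $\p D\cup\T$. Apart from $m$ points, this set consists of disjoint analytic arcs. The theorems of Morera and Liouville give $C=\Ca_D$.

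Thus $4\p_z\psi=\lambda(H'-\bar z)=\lambda\p_zf$ in $D$. With the right choice of constant, $\psi=\lambda f/4$ on $\overline D$, and this vanishes on $\p D$.
\end{proof}

On $\p D_H$ we have $r^2=c+2\Re H$. Therefore
\begin{equation}\label{speed}
-r\p_r\psi=\frac\lambda2\Big(c-\Re\sum_j(j-2)h_jz^j\Big)\ge\frac\lambda2(1-\mu)\qquad\text{on }\p D_H,
\end{equation}
with equality at $z=1$.

\begin{lemma}\label{compact}
Let $m\ge3$. Every sequence of positive solutions $(H_n,\lambda_n)$ has a subsequence along which $\lambda_n\to\lambda$ and $H_n'\to H'$ in $A$, and one of the following holds.
\begin{enumerate}
\item[(i)] $H=0$, and $R_{H_n}\to1$ uniformly.
\item[(ii)] $(H,\lambda)$ is a positive solution, and $R_{H_n}\to R_H$ uniformly and in $C^\infty_{\rm loc}(0,2\pi/m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a subsequence with $H_n\to H$ in $K$ and $\lambda_n\to\lambda\in[1/m,2/m]$. Then $S_{H_n}\to S_H$ in $A$. So \eqref{SC} passes to the limit, and it shows that $H_n'\to H'$ in $A$. Also $c\ge1/3$.

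The functions $f_n$ converge uniformly to $f$ on $\overline\D$, and $f$ has exactly one zero on each closed radius. This gives uniform convergence of the boundaries. Smooth convergence where $R_H<1$ follows from the implicit function theorem.
\end{proof}

\section{Critical solutions have right-angle corners}

\begin{proposition}\label{corner}
If $(H,\lambda)$ is a critical positive solution, then $D=D_H$ has $m$ right-angle corners and satisfies \eqref{asym}.
\end{proposition}

\begin{proof}
Write $u=1-z=\rho e^{i\varphi}$. Since $H'(1)=1$, for $z\in\D$ we have
\[
H(z)=H(1)-u+u^2W(z),\qquad W(z)=\sum_{n\ge0}w_nz^n,\qquad w_n=\sum_j(j-1-n)^+h_j .
\]
Consequently
\begin{equation}\label{fW}
f(z)=\rho^2\big(2\Re(e^{2i\varphi}W(z))-1\big).
\end{equation}

\emph{Step 1: $D$ contains a cone with vertex $1$.}
We have $2W(r)\ge2w_0=1+c$. The $w_n$ are nonincreasing, so $(1-r)W(r)$ is nonincreasing. That is, $W'(r)\le W(r)/(1-r)$. Hence
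\[
|W(re^{i\theta})-W(r)|\le\frac{|\theta|}{1-r}\,W(r).
\]
If $|\varphi|\le\delta$ and $0<\rho\le\delta$, it follows that $\Re(e^{2i\varphi}W(z))=W(|z|)(1+O(\delta))$. For small $\delta$, \eqref{fW} then gives $f(z)>0$.

\emph{Step 2: a bound for $H'''$.}
Since $\Ca_\D=\bar z$ in $\D$, \eqref{inside} gives $\lambda H'=\Ca_{\D\setminus D}$ in $D$. Therefore
\begin{equation}\label{H3}
\lambda\rho\,H'''(1-\rho)=\frac2\pi\int_{E_\rho}\frac{dA(v)}{(v-1)^3},\qquad E_\rho=\{v:1-\rho v\in\D\setminus D\}.
\end{equation}
By Step 1, the sets $E_\rho$ stay a fixed distance away from $v=1$ as $\rho\to0$. So the right side is bounded. As the coefficients of $H$ are nonnegative,
\[
|H'''(z)|\le H'''(|z|)\le\frac C{1-|z|}\qquad\text{in }\D .
\]

Put $L(\rho)=H''(1-\rho)$. In each Stolz angle $|\varphi|\le\varphi_0<\pi/2$ we obtain, for small $\rho$,
\[
H''(1-tu)=L(\rho)+O(1+|\log t|),\qquad0<t\le1 .
\]
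We insert this into Taylor's formulas
\begin{equation}\label{Taylor}
W(z)=\int_0^1(1-t)H''(1-tu)\,dt,\qquad1-H'(z)=u\int_0^1H''(1-tu)\,dt .
\end{equation}
Let $L_0=L(0+)=2W(1-)\in[1+c,\infty]$. If $L_0=\infty$, we find
\begin{equation}\label{slow}
2W(z)=L(\rho)(1+o(1)),\qquad1-H'(z)=uL(\rho)(1+o(1)),
\end{equation}
uniformly in Stolz angles as $\rho\to0$. If $L_0<\infty$, then $H''$ is continuous on $\overline\D$, and \eqref{slow} again holds.

\emph{Step 3: the angle.}
Define $\alpha\in(0,\pi/4]$ by $\cos2\alpha=1/L_0$. By \eqref{fW} and \eqref{slow},
\begin{equation}\label{blow}
\frac{f(z)}{\rho^2L(\rho)}=\cos2\varphi-\cos2\alpha+o(1)
\end{equation}
uniformly in Stolz angles. So the indicator of $E_\rho$ converges almost everywhere to that of $\{\alpha<|\arg v|<\pi/2\}$. For $0<|\varphi|<\pi$,
\[
\int_0^\infty\frac{t\,dt}{(te^{i\varphi}-1)^3}=-\frac12e^{-2i\varphi}.
\]
Dominated convergence in \eqref{H3} now gives $\lambda\rho H'''(1-\rho)\to(\sin2\alpha)/\pi>0$. Integrating in $\rho$, we see that $L_0=\infty$. Hence $\alpha=\pi/4$, and
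\begin{equation}\label{kappa}
\rho H'''(1-\rho)\to\kappa:=\frac1{\pi\lambda},\qquad L(\rho)\sim\kappa\log(1/\rho).
\end{equation}

By \eqref{blow}, $f<0$ on the segments $\varphi=\pm\pi/3$ near $1$. Since $f$ decreases along radii, $\p D$ lies between these segments near $1$. Using \eqref{blow} once more, $\varphi\to\mp\pi/4$ along $\p D$ as $\theta\to0\pm$. There, by \eqref{slow},
\[
\p_zf=\bar u-(1-H'(z))=-uL(\rho)(1+o(1)).
\]
It follows that
\[
\frac{R_H'}{R_H}=\frac{\Im(z\p_zf)}{\Re(z\p_zf)}\to\mp1\qquad\text{as }\theta\to0\pm .
\]
So $D$ has $m$ right-angle corners.

\emph{Step 4: the next term.}
The functions $v\mapsto\rho vH'''(1-\rho v)$ are locally bounded in $\Re v>0$ as $\rho\to0$. By \eqref{kappa} and Vitali's theorem, $uH'''(1-u)\to\kappa$ uniformly in Stolz angles. Hence
\[
H''(1-tu)=L(\rho)-\kappa(\log t+i\varphi)+o(1+|\log t|),
\]
and \eqref{Taylor} gives $2W=L(\rho)+\kappa(3/2-i\varphi)+o(1)$. On $\p D$, equation \eqref{fW} becomes
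\[
L(\rho)\cos2\varphi=1-\kappa\pi/4+o(1).
\]
Together with \eqref{kappa} and $4\lambda-1=3-8\Omega$, this is \eqref{asym}.
\end{proof}

Lemma \ref{bounds} and Propositions \ref{exist}, \ref{patch} and \ref{corner} give the patches asserted in Theorem \ref{T3}. The next section shows that the limits in Theorem \ref{T1} also come from critical positive solutions, so they too satisfy \eqref{asym}.

\section{The whole branch is positive}

Let $m\ge3$. The main task is to show that V-states close to a positive one are positive. Consider noncircular normalized symmetric V-states $D_n$ with real analytic boundaries. Let $R_n,\lambda_n,c_n,H_n=\sum h_j^{(n)}z^j$ and $\Ca_n$ be their data, as in \eqref{inside}. Assume that $\lambda_n\to\lambda$ and $R_n\to R$ in $C^1$, and that the limit $D=\{r<R\}$ is of one of two kinds:
\begin{enumerate}
\item[(A)] $D=D_H$, where $(H,\lambda)$ is a positive solution with $\mu<1$;
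\item[(B)] $D=\D$, $H=0$, $c=1$ and $\lambda=1/m$.
\end{enumerate}
Then $\Ca_n\to\Ca_D$ uniformly on $\C$. By \eqref{inside}, $H_n\to H$ locally uniformly in $D$.

\begin{lemma}\label{cont}
The function $H$, and the functions $H_n$ for large $n$, extend holomorphically to a fixed disc of radius greater than $1$ about the origin. On this disc $H_n\to H$ uniformly.
\end{lemma}

\begin{proof}
Call a point $z$ \emph{good} if the segment $[0,z]$ has a convex open neighbourhood to which the germs at $0$ of $H$ and of all but finitely many $H_n$ continue holomorphically, with $H_n\to H$ uniformly there. The good set is open and star-shaped, and the continuations agree on overlaps. By compactness it suffices to show that every point of $\overline\D$ is good.

Let $S_n$ be the Schwarz function of $\p D_n$. The formula
\begin{equation}\label{ext}
\lambda_nH_n'=S_n-\Ca_n\qquad\text{outside }D_n
\end{equation}
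continues $H_n$ across $\p D_n$. The identity
\begin{equation}\label{En}
zS_n=c_n+H_n(z)+H_n(S_n)
\end{equation}
holds on $\p D_n$, and hence near it. Differentiating it and using \eqref{ext}, we get on the outer side of $\p D_n$
\begin{equation}\label{ODE}
S_n'=\Phi_n(z,S_n),\qquad\Phi_n(z,v)=\frac{(1-\lambda_n)v-\Ca_n(z)}{\lambda_n\,(z-H_n'(v))} .
\end{equation}

\emph{Step 1: the points of $\overline D$ are good.}
For $v\in\overline{D_n}$ we have $\lambda_nH_n'(v)=\bar v-\Ca_n(v)$. On $\p D$ we have $|z-H'(\bar z)|\ge(1-\mu)|z|>0$. So for $(z,v)$ near $\{(\zeta,\bar\zeta):\zeta\in\p D\}$ with $v\in\overline{D_n}$, the denominators in \eqref{ODE} are bounded away from zero. There the $\Phi_n$ are uniformly bounded and equicontinuous.

Fix $\theta$, put $\zeta=R_n(\theta)e^{i\theta}$, and follow the ray $z=\zeta+te^{i\theta}$, $t\ge0$. The derivative of $\overline{S_n(z)}$ with respect to $t$ at $t=0$ is the mirror image $e^*$ of $e^{i\theta}$ in the tangent line at $\zeta$. Since $R_n\to R$ in $C^1$, a truncated cone with vertex $\zeta$ and axis $e^*$ lies in $D_n\cup\{\zeta\}$. Its height and its half-angle $\gamma$ can be taken independent of $\theta$ and of large $n$.

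By \eqref{ODE} and equicontinuity, there is $\delta>0$, independent of $n$ and $\theta$, such that
\[
\big|\overline{S_n(z)}-\zeta-te^*\big|\le\tfrac12t\sin\gamma
\]
for as long as $t\le\delta$ and $S_n$ continues along the ray with values in $\overline{D_n}$. For $t>0$ this keeps $\overline{S_n(z)}$ strictly inside the cone. Since $D_n$ is invariant under conjugation, $S_n(z)$ stays strictly inside $D_n$. Now $\Phi_n$ is holomorphic at the relevant points of $(\C\setminus\overline{D_n})\times D_n$. So the solution of \eqref{ODE} continues holomorphically up to $t=\delta$.

By \eqref{ext}, $H_n$ continues along every ray up to radius $R_n(\theta)+\delta$, with $H_n'$ uniformly bounded. It is therefore holomorphic and uniformly bounded in the star-shaped domain $\{r<R_n(\theta)+\delta\}$. By Vitali's theorem, all points of $\overline D$ are good. This settles case (B).

\emph{Step 2: the rest of $\overline\D$.}
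Suppose that $z_0$ is a point of least modulus that is not good, and that $r=|z_0|\le1$. Then $z_0\notin\overline D$, and $H_n\to H$ locally uniformly in $|z|<r$. Let $S=\Ca_D+\lambda H'$. By Proposition \ref{patch}, $v_0=S(z_0)$ satisfies $|v_0|<r$, so $|H'(v_0)|<|z_0|$. Thus, for large $n$, the $\Phi_n$ are holomorphic and uniformly bounded in a fixed neighbourhood of $(z_0,v_0)$.

Take $z_1\in[0,z_0)\setminus\overline D$. On $[0,z_1]$ the functions $\Ca_n+\lambda_nH_n'$ converge uniformly to $S$, and $|S|\le|z_1|<r$ there. So for large $n$ the identity theorem carries \eqref{En} along the ray from $\p D_n$ to $z_1$. If $z_1$ is close to $z_0$, it follows that \eqref{ODE} holds near $z_1$.

Fix $z_1$ close enough to $z_0$. Then Cauchy's existence theorem continues $S_n$, for large $n$, to a fixed disc about $z_1$ that contains $z_0$, with a uniform bound. By \eqref{ext} and Vitali's theorem, $z_0$ is good. This is a contradiction.
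\end{proof}

\begin{proposition}\label{open}
In case \textup{(B)} assume also that $h_m^{(n)}\ge0$. Then in both cases, for large $n$, the pair $(H_n,\lambda_n)$ is a positive solution and $D_n=D_{H_n}$.
\end{proposition}

\begin{proof}
Choose $\rho'>1$, smaller than the radius in Lemma \ref{cont}, with $H'(\rho')<1$. The continuous function $S=\Ca_D+\lambda H'$ has modulus at most $1$ on $\overline\D$. Choose $\rho\in(1,\rho')$ such that $|S|<\rho'$ for $|z|\le\rho$. For large $n$ the same bound holds for $S_n=\Ca_n+\lambda_nH_n'$. Hence \eqref{En} holds on the whole region between $\p D_n$ and the circle $|z|=\rho$, including that circle.

Let $A_\rho$ be the algebra of Laurent series with norm $\|a\|=\sum|a_k|\rho^k$. Let $a$ be a constant and let $G=\sum g_jz^j\in A_\rho$. Consider the map
\[
v\mapsto(a+G(z)+G(v))/z
\]
on the closed unit ball of $A_\rho$. At $(a,G)=(c,H)$ we have the strict inequalities
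\[
c+H(\rho)+H(1)=1+H(\rho)-H(1)<\rho,\qquad H'(1)<\rho .
\]
So for $(a,G)$ near $(c,H)$ the map is a contraction of the ball into itself. Its fixed point $T(a,G)$ is an analytic function of $(a,G)$, by the implicit function theorem.

Let $N(a,G)=\sum N_j(a,G)z^j$ be the part of $G(T(a,G))$ with positive exponents. It has two properties.
\begin{itemize}
\item If $a\ge0$ and $G\succeq0$, then $N(a,G)\succeq0$. This is seen by iterating from $v=0$.
\item We have $N(a,0)=0$, and the derivative of $N$ in $G$ vanishes at $G=0$. Indeed, this derivative sends $G$ to the part of $G(a/z)$ with positive exponents.
\end{itemize}

For large $n$ we have $|H_n'(v)|<1$ for $|v|\le\rho'$. So for $|z|=\rho$ the equation $zv=c_n+H_n(z)+H_n(v)$ has at most one root in that disc. Therefore $S_n=T(c_n,H_n)$ on $|z|=\rho$. The Laurent series of $z\Ca_n$ has no positive exponents. Comparing coefficients in \eqref{En} gives
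\begin{equation}\label{coef}
(\lambda_nj-1)h_j^{(n)}=N_j(c_n,H_n).
\end{equation}

Put $H_n^\sharp=\sum|h_j^{(n)}|z^j$ and $J_n=\{j:h_j^{(n)}<0\}$. Since $H\succeq0$, both $H_n$ and $H_n^\sharp$ converge to $H$ in $A_\rho$. Also $c_n\to c>0$, so $N(c_n,H_n^\sharp)\succeq0$. Then \eqref{coef} gives
\begin{equation}\label{neg}
\sum_{j\in J_n}(\lambda_nj-1)|h_j^{(n)}|\rho^j\le\|N(c_n,H_n^\sharp)-N(c_n,H_n)\|\le M_n\sum_{j\in J_n}|h_j^{(n)}|\rho^j .
\end{equation}
Here the constants $M_n$ are bounded in case (A), and $M_n\to0$ in case (B).

In case (A), all $h_j$ are positive by Lemma \ref{bounds}. So each fixed $j$ lies outside $J_n$ for large $n$. Eventually $\lambda_nj-1>M_n$ for all $j\in J_n$, and \eqref{neg} forces $J_n=\emptyset$. Also $h_m^{(n)}>0$.

In case (B), $m\notin J_n$ by assumption, and $\lambda_nj-1\ge1/2$ for $j\ge2m$. So again $J_n=\emptyset$ for large $n$. If $h_m^{(n)}=0$, then \eqref{coef} gives
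\[
\tfrac12\|H_n\|\le\|N(c_n,H_n)\|\le o(1)\|H_n\| .
\]
This makes $H_n=0$ and $D_n$ a disc, which was excluded. So $h_m^{(n)}>0$ in this case too.

In both cases $H_n\succeq0$ and $H_n'(1)<1$, so $H_n\in K\setminus\{0\}$. The series $S_{H_n}$ and $T(c_n,H_n)$ are coefficientwise limits of the same iteration, so their coefficients agree. Thus \eqref{coef} is \eqref{SC}. Taking $j=m$ shows that $\lambda_n\ge1/m$. Finally, $R_n(\theta)$ and $R_{H_n}(\theta)$ are both the first zero of $c_n+2\Re H_n-|z|^2$ on the ray of angle $\theta$. So $D_n=D_{H_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\lambda_s=1-2\Omega_s$. Let $I$ be the set of $s>0$ such that $D_s=D_{H_s}$ for a positive solution $(H_s,\lambda_s)$.

\emph{$I$ is open.} If $s\in I$, then $\mu_s<1$, since otherwise $D_s$ would have corners by Proposition \ref{corner}. Now apply case (A) of Proposition \ref{open}.

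\emph{$I$ is closed in $(0,\infty)$.} This follows from Lemma \ref{compact}. Alternative (i) of that lemma is excluded by property (c) of Theorem HMW.

\emph{$I$ contains all small $s>0$.} Suppose that $s_n\to0$ and $s_n\notin I$. By case (B) of Proposition \ref{open}, $h_m^{(n)}<0$ for large $n$. Rotate $D_{s_n}$ by $\pi/m$ and renormalize; this changes the sign of $h_m^{(n)}$. By the same proposition, the rotated patch comes from a positive solution. Its radius is then largest at $\theta=0$. This means $R_{s_n}(\pi/m)\ge R_{s_n}(0)$, contrary to (c).

So $I=(0,\infty)$, and \eqref{Om} follows from Lemma \ref{bounds}.

The normalized patch $D_s$ lies in $\D$. The patch of capacity $1$ is therefore its dilate by a factor at least $1$, and dilation multiplies $\nabla\psi$ by that factor. By \eqref{speed}, the minimum in property (d) is at least $(1-\mu_s)/(2m)$. Hence $\mu_s\to1$ as $s\to\infty$.

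Given $s_n\to\infty$, apply Lemma \ref{compact}. Since $H_{s_n}'\to H'$ in $A$ along a subsequence, the limit has $\mu=1$. So it is a critical positive solution, and the boundaries converge as stated. By Lemma \ref{bounds} and Propositions \ref{patch} and \ref{corner}, the limit is a V-state with $m$ right-angle corners that satisfies \eqref{Om} and \eqref{asym}. Finally, $R_*$ is nonincreasing on $[0,\pi/m]$ by (c). It is analytic and nonconstant on $(0,\pi/m)$, so it is strictly decreasing.
\end{proof}

\section{Cat's eyes: proof of Theorem \ref{T2}}\label{S6}

Let $D$ be a patch $D_s$ with $s>0$, or one of the limits in Theorem \ref{T1}. Then $D=D_H$ for a positive solution $(H,\lambda)$, and $R=R_H$ is decreasing on $[0,\pi/m]$. Put $r_0=R(\pi/m)<1$.

\emph{Step 1: the sign of $\psi_\theta$.}
This step is the nodal property used in \cite{HMW}. The function $\psi_\theta$ is continuous. It vanishes at infinity and on the sides of the sector $0<\theta<\pi/m$. In the sector, $\Delta\psi_\theta=-\p_\theta\mathbf 1_D$ is a nonzero nonnegative measure. So $\psi_\theta<0$ there, and all critical points of $\psi$ lie on the symmetry rays. By Hopf's lemma, outside $\overline D$ we have
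\begin{equation}\label{hopf}
\psi_{\theta\theta}(r,0)<0<\psi_{\theta\theta}(r,\pi/m).
\end{equation}

\emph{Step 2: $\Re\zeta^m>-r_0^m$ for all $\zeta\in D$.}
Put
\[
a_k=km\,h_{km},\qquad\beta=\sum_{k\ge3}a_k,\qquad\rho_0=r_0^m,\qquad\ell=\log(1/\rho_0).
\]
We have $\sum a_k\le1$. From \eqref{key} and $\lambda>1/m$ we get
\begin{equation}\label{a1}
a_1>\sum_{k\ge3}\Big(1-\frac2k\Big)a_k\ge\sum_{k\ge3}\frac{a_k}k .
\end{equation}
In particular $a_1>\beta/3$, so $\beta<3/4$. The equation $f(r_0e^{i\pi/m})=0$ and \eqref{a1} give
\begin{equation}\label{ell}
\ell\ge\frac m2(1-r_0^2)=\sum_{k\ge1}\frac{a_k}k\big(1-(-\rho_0)^k\big)\ge a_1+\sum_{k\ge3}\frac{a_k}k>\frac23\beta .
\end{equation}

For $|q|\le1$ let $F(q)=|q|^{2/m}-c-2\Re\sum_k h_{km}q^k$, so that $F(z^m)=-f(z)$. Consider points
\[
q=-\rho_0+iy=-\rho e^{-i\alpha},\qquad y>0,\quad\rho\le1,\quad0<\alpha<\pi/2 .
\]
At such a point,
\[
\p_yF=\frac2m\,y\,\rho^{2/m-2}\Big(1+\rho^{2-2/m}\sum_{k\ge2}a_k\frac{\Im q^{k-1}}y\Big).
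\]
The term $k=2$ is nonnegative. So the bracket is at least $1-\beta\sup_{n\ge2}Q_n$, where
\[
Q_n=\rho^n\,\frac{|\sin n\alpha|}{\sin\alpha}.
\]

If $\sin\alpha\ge3/4$, then $\beta Q_n\le4\beta/3<1$. Suppose instead that $\sin\alpha<3/4$. The ratio $\log(1/\cos\alpha)/\sin\alpha$ increases with $\alpha$, so it is at most $\frac23\log\frac{16}7<\frac59$. With $x=n\log(1/\rho)$ we have $\ell=x/n+\log(1/\cos\alpha)$. Using $|\sin n\alpha|\le\min(1,n\sin\alpha)$, we get
\[
\ell Q_n\le e^{-x}\big(x+\tfrac59\big)\le e^{-4/9}.
\]
By \eqref{ell}, $\beta Q_n\le\frac32e^{-4/9}<1$.

Thus $\p_yF>0$. Since $F(-\rho_0)=0$ and $F$ is even in $y$, no point $\zeta\in D$ has $\Re\zeta^m=-\rho_0$. As $D$ is connected and contains $0$, the claim follows.

\emph{Step 3: the critical points.}
Let $z=re^{i\theta}\notin\overline D$. We have $r\psi_r=\Omega r^2-\frac12\Re(z\Ca_D)$. Averaging over the rotations of $D$ and rescaling, we obtain
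\[
\frac{\psi_r}r=\Omega-\frac1{2\pi}\int_{D/r}\Re\frac1{1-e^{-im\theta}\zeta^m}\,dA(\zeta).
\]
Differentiating in $r$ gives
\[
\p_r\Big(\frac{\psi_r}r\Big)=\frac1{2\pi r^3}\int_0^{2\pi}R(\vartheta)^2\,\Re\frac1{1-(R(\vartheta)e^{i\vartheta}/z)^m}\,d\vartheta .
\]
The integrand is positive if $r>1$. By Step 2 it is also positive if $\theta=\pi/m$ and $r>r_0$.

Moreover $\psi_r<0$ on $\overline D\setminus\{0\}$, except at corners, where $\nabla\psi=0$. At infinity $\psi_r/r\to\Omega>0$. So on the ray $\theta=\pi/m$ the function $\psi_r$ has exactly one positive zero $r_c$. It satisfies $r_c>r_0$, and $\psi_{rr}>0$ there. Since $\psi_{r\theta}=0$ on the symmetry rays, \eqref{hopf} shows that this point is a nondegenerate minimum of $\psi$, that is, a centre.

If $\mu<1$, the same argument gives exactly one positive zero $r_\times>1$ on the ray $\theta=0$, and it is a nondegenerate saddle. If $\mu=1$, the only positive zero on that ray is the corner $r=1$. This proves all the assertions about critical points. From now on $\mu<1$, and we put $\psi_\times=\psi(r_\times,0)<0$.

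\emph{Step 4: the sign of $\psi_r$.}
By \eqref{outside} and $p_n\ge0$, we have $\psi_r(r,\theta)\ge\psi_r(r,0)$ for $r\ge1$. Hence
\begin{equation}\label{out}
\psi_r>0\qquad\text{for }r>r_\times .
\end{equation}

On $U=\{R(\theta)<r<r_\times\}$ put
\[
t=\log r,\qquad\sigma=\log(r_\times/r),\qquad Y=\psi_t+\frac{\psi-\psi_\times}\sigma .
\]
Since $\psi_{tt}+\psi_{\theta\theta}=2\Omega r^2$ in $U$,
\[
Y_{tt}+Y_{\theta\theta}-\frac2{\sigma^2}Y=2\Omega r^2\Big(2+\frac1\sigma\Big)>0 .
\]

We check the boundary values of $Y$. By Step 1, $Y\to-\infty$ at the points of the circle $r=r_\times$ other than the saddles. At a saddle, $\psi_t\to0$ and $\psi-\psi_\times\le\psi(r,0)-\psi_\times=O(\sigma^2)$, so $\limsup Y\le0$.

By \eqref{hopf}, $t\mapsto\psi(e^t,0)$ is convex for $t\ge0$. It vanishes at $t=0$, where its slope is $-\frac\lambda2(1-\mu)$. Therefore $-\psi_\times\le\frac\lambda2(1-\mu)\log r_\times$. On $\p D$ we have $\psi=0$ and $\sigma\ge\log r_\times$, so \eqref{speed} gives $Y\le0$ there.

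By the maximum principle, $Y<0$ in $U$. Hence
\begin{equation}\label{in}
\psi_r<0\qquad\text{wherever }0<r<r_\times\text{ and }\psi\ge\psi_\times .
\end{equation}

\emph{Step 5: the phase portrait.}
On the circle $r=r_\times$ we have $\psi\le\psi_\times$, with equality only at the saddles. Also $\psi\to\infty$ at infinity. By \eqref{out} and \eqref{in}, every nonconstant orbit at a level above $\psi_\times$ is a polar graph. For the same reason, $\{\psi=\psi_\times\}$ is the union of two polar graphs, one in $r\le r_\times$ and one in $r\ge r_\times$. They meet exactly at the saddles, so they form the heteroclinic orbits. The region between them is $\{\psi<\psi_\times\}$.

Finally, let $\psi(r_c,\pi/m)<\eta<\psi_\times$. We have $\psi(r,0)>\eta$ for all $r$, and $\psi_\theta<0$ in the sector. So the part of $\{\psi=\eta\}$ with $0\le\theta\le\pi/m$ is a graph $\theta=\Theta(r)$ over the set $\{r:\psi(r,\pi/m)\le\eta\}$. By Step 3 this set is a compact interval around $r_c$, and $\Theta=\pi/m$ exactly at its endpoints. The graph and its mirror image form one periodic orbit around the centre. \qed

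\end{document}
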